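# Estimating Trace Distance and Fidelity from Unlabeled Histograms

Claude

*Autonomous unpublished manuscript*

## Abstract

Trace distance and fidelity are the standard ways to compare two quantum states. Tomography estimates either one to additive error $\varepsilon$ from $O(d^2/\varepsilon^2)$ copies in dimension $d$. We show that the sample complexity of both problems is
$$\Theta\!\left(\frac{d^2}{\max\{(\varepsilon\log d)^2,\ (\varepsilon\log d)^4\}}\right),$$
which is $\Theta(d^2/\log^4 d)$ at constant accuracy. For low-rank states, the rank replaces $d$. The estimator writes each quantity as the mean of an unlabeled eigenvalue histogram and recovers that mean by a noncommutative Poisson deconvolution. Over a wide range of accuracies, a convex program recovers the whole histogram at the same cost.

## 1 Introduction

Comparing two sources is a basic statistical task, and it arises in quantum experiments whenever a device is certified or two platforms are checked against each other. For states $\rho,\sigma$ on $\mathbb C^d$, the usual measures are the trace distance and the fidelity,
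$$T(\rho,\sigma)=\tfrac12\|\rho-\sigma\|_1,\qquad F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1 .$$
Let $n_T^\star(d,\varepsilon)$ be the least $n$ such that some joint measurement on $n$ copies of each state estimates $T$ within $\varepsilon$, with probability at least $2/3$, for every pair $\rho,\sigma$. Define $n_F^\star$ likewise.

The direct approach learns both states and uses $O(d^2/\varepsilon^2)$ copies [OW16, HHJWY17, PSTW25]. It pays for eigenvectors, although $T$ and $F$ do not change when both states are rotated together. For discrete distributions, discarding the labels saves a logarithmic factor [VV11, JHW18]. Similar savings were recently found for the spectrum of one quantum state [PSTW26, BST26].

A pair of states is harder, because there is no common eigenbasis and hence no list of pairs $(p_i,q_i)$ to work with. To our knowledge, it has been open whether $o(d^2)$ copies suffice, even at constant accuracy. We settle the problem up to constant factors: there are constants $d_0,\varepsilon_0>0$ such that, for all $d\ge d_0$ and $0<\varepsilon\le\varepsilon_0$,
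$$n_T^\star(d,\varepsilon)\asymp n_F^\star(d,\varepsilon)\asymp\frac{d^2}{\max\{(\varepsilon\log d)^2,(\varepsilon\log d)^4\}}.\tag{1}$$
The upper bounds are our main contribution. The lower bounds follow the work of Wang [Wan26], and we include a short proof.

### 1.1 Model and methodology

Our method resembles, and our convex fit in Section 3.2 adapts, the framework of Ma and Yang [MY25] for classical frequency counts. They replace the labeled probabilities by their histogram, fit a fractional histogram by convex optimization, and control plug-in functionals through Poisson deconvolution. We first need a histogram that describes a noncommuting pair.

Put $A_1=\sqrt\rho$ and $A_2=\sqrt\sigma$, and consider two cases:
$$\text{(T)}\quad B=\begin{pmatrix}A_1^*\\A_2^*\end{pmatrix},\ J=\begin{pmatrix}I&0\\0&-I\end{pmatrix};\qquad
\text{(F)}\quad B=\begin{pmatrix}A_1&0\\0&A_2\end{pmatrix},\ J=\begin{pmatrix}0&I\\I&0\end{pmatrix}.$$
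Let $Q=B^*JB$. In case (T), $Q=\rho-\sigma$. In case (F), the eigenvalues of $Q$ are plus and minus the singular values of $\sqrt\rho\sqrt\sigma$. If $\mu_1,\dots,\mu_d$ are the $d$ largest eigenvalues of $Q$, define its histogram and tail count by
$$\pi_Q=\sum_{i=1}^d\delta_{\max\{\mu_i,0\}},\qquad N(t)=\pi_Q((t,1]),\quad t\ge0.$$

The method has three steps.

- *Linearization.* We express $N(t)$ through the number of positive eigenvalues of a matrix that is affine in $B$ and $B^*$.
- *Poisson deconvolution.* We smooth this count and estimate it without bias. The smoothing scale can be taken a factor $\log d$ below the noise level.
- *Plug-in.* We integrate the estimated counts, or fit a fractional histogram to them. No classical mixture likelihood is available here, so an $\ell_1$ fit replaces the maximum likelihood program of [MY25].

### 1.2 Applications to functional estimation

Both targets are linear in the histogram. The integral
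$$\int x\,\pi_Q(dx)=\int_0^1N(t)\,dt\tag{2}$$
equals $T$ in case (T) and $F$ in case (F). Thus (1) bounds the cost of tolerant certification, which asks whether $T\le a$ or $T\ge a+3\varepsilon$. An estimate of $\pi_Q$ also gives all Lipschitz functionals of the eigenvalues at once.

### 1.3 Related work

**Comparing states.** Deciding between $\rho=\sigma$ and $T\ge\varepsilon$ takes $\Theta(d/\varepsilon^2)$ copies [BOW19]. For low-rank states, estimators whose cost does not depend on the ambient dimension appear in [GP22, WZ24, LT26]. We know of none whose cost is $o(r^2)$ for general pairs of rank $r$.

**Spectrum and entropy estimation.** Pelecanos, Spilecki, Tang and Wright [PSTW26] estimated the spectrum of one state from $O(d^2(\log\log d/\log d)^2)$ copies. Bakshi, Singh and Tan [BST26] obtained the optimal rate, and Chen, Gao and Wang [CGW26] treated the von Neumann entropy. These are the closest upper bounds. Spectrum estimation gives $T$ and $F$ when $\sigma=I/d$, but separate spectra do not determine either quantity in general.

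Nearly quadratic lower bounds for spectral problems were proved by Fanizza, O'Donnell and Wadhwa [FOW26] and by Wang [Wan26]. Wang's framework combines Haar-random directions with moment matching and covers closeness estimation. We claim no priority for Theorem 3.

**Tools.** Averages of permutation operators were used to estimate traces in [BOW19]. We also use linearization [HT05], the inertia formula [Hay68], coherent states [Bar61, Gla63], the quantum union bound [Gao15], and moment-matched priors [LNS99, WY16].

### 1.4 Notation

We write $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_{\rm op}$ for the trace, Frobenius and operator norms. The number of positive eigenvalues of $H$ is $n_+(H)$. Constants in $\lesssim$ and $\asymp$ are universal, and $d$ exceeds a universal constant throughout. Set
$$q=\min\{n^{-1/4},\sqrt{d/n}\},\qquad K=\frac{\log d}{20},\qquad \delta=\frac qK,\qquad \varepsilon_n=\delta\sqrt d .$$

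## 2 The Poisson regime

### 2.1 Counting with Poisson many copies

Take independent $\mathrm{Poi}(n)$ numbers of copies of $\rho$ and of $\sigma$. Expectations and standard deviations of observables refer to this mixed experiment.

For a word $w=w_1\cdots w_k$ in the letters $\rho,\sigma$, define
$$\widehat{\operatorname{tr}w}=n^{-k}\sum U(i_1,\dots,i_k).$$
The sum runs over distinct copies such that $i_l$ is a copy of $w_l$. The operator $U$ shifts these copies cyclically, with $\operatorname{tr}[U(X_1\otimes\cdots\otimes X_k)]=\operatorname{tr}(X_1\cdots X_k)$. Extend the hat linearly to *trace polynomials*, meaning linear combinations of constants and traces of words.

**Proposition 1.** *Let $\Phi$ be a trace polynomial with $\widehat\Phi$ Hermitian. Let $Z_1,Z_2$ be independent $d\times d$ matrices of independent standard complex Gaussians. Then $\mathbb E\widehat\Phi=\Phi(\rho,\sigma)$, and*
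$$\operatorname{Var}\widehat\Phi=\mathbb E\Big|\Phi\Big(A_1\big(A_1^*+\tfrac{Z_1}{\sqrt n}\big),\,A_2\big(A_2^*+\tfrac{Z_2}{\sqrt n}\big)\Big)-\Phi(\rho,\sigma)\Big|^2 .$$

The noise perturbs $A_i^*$ but leaves $A_i$ fixed. This one-sided form is what produces the fourth power in (1).

### 2.2 Basic properties of the linearized histogram

Partition $[0,1]$ into $I_0=[0,1/d]$ and the nonempty sets $I_j=(4^{j-1}/d,4^j/d]\cap[0,1]$, $j\ge1$. Put $\lambda_j=2^j/\sqrt d$. For $t\in I_j$, let
$$H_t=\begin{pmatrix}-(t/\lambda_j)I&B^*\\B&-\lambda_jJ\end{pmatrix}.$$
Let $c_t(u)$ be the number of eigenvalues of $H_t$ in $[-u,u]$.

**Proposition 2.** *We have $N(t)=n_+(H_t)-d$. Moreover, for every $u>0$,*
$$\int_0^1c_t(u)\,dt\lesssim\sqrt d\,(u+du^3).$$

The matrix $H_t$ may have many eigenvalues near zero at a particular $t$. The proposition says that this is rare on average, without any separation assumption. We can therefore replace $n_+(H_t)$ by a smooth function of $H_t$.

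**Proposition 3.** *Suppose $\varepsilon_n\le1$. There are Hermitian observables $\widehat N_t$, $0\le t\le1$, such that for all $\rho,\sigma$,*
$$\int_0^1|\mathbb E\widehat N_t-N(t)|\,dt\lesssim\varepsilon_n,\qquad \int_0^1\operatorname{sd}(\widehat N_t)\,dt\lesssim d^{-1/5}\varepsilon_n .$$
*Each $\widehat N_t$ is a linear combination of permutations of the copies, with coefficients piecewise polynomial in $t$ and independent of $\rho,\sigma$.*

The proofs are in Appendix B.

## 3 Theoretical guarantees

### 3.1 Rate of convergence

In view of (2), we measure the single observable $\int_0^1\widehat N_t\,dt$.

**Theorem 1.** *Suppose $\varepsilon_n\le1$. From $2n$ copies of each state, either $T$ or $F$ can be estimated with probability at least $0.9$ to within*
$$O(\varepsilon_n)=O\!\left(\frac1{\log d}\min\Big\{\frac{\sqrt d}{n^{1/4}},\ \frac d{\sqrt n}\Big\}\right).$$

There are two regimes.

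- *Large-sample regime.* For $n\ge d^2$, the error is $d/(\sqrt n\log d)$, a factor $\log d$ below the guarantee from tomography.
- *Large-dimension regime.* For $d^2/\log^4d\lesssim n<d^2$, the states cannot be learned. Their distance can still be estimated, with error $\sqrt d/(n^{1/4}\log d)$.

The proof expands the fluctuation of $\widehat N_t$ in powers of the Gaussian noise. The expansion is governed by the Frobenius norm of an off-diagonal block of the resolvent of $H_t$, and it converges at distance of order $q$ from the real axis. Smoothing at scale $q/K$ then costs a factor $e^{O(K)}$ in standard deviation. This is a small power of $d$, which we can afford.

### 3.2 Simultaneous estimation via a convex fit

Suppose $d^{-1/8}\le\varepsilon_n\le1$. Partition $[0,1]$ into intervals $\Delta_1,\dots,\Delta_L$. The first is $[0,\varepsilon_n/d]$, and subsequent endpoints grow by the factor $1+\varepsilon_n$ until they are truncated at $1$.

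Measure the observables $O_j=\int_{\Delta_j}\widehat N_t\,dt$ in order, on the same copies. Each measurement only records the bin containing $O_j$, in a uniformly shifted grid of width $\varepsilon_n/L$. Let $Y_j$ be the midpoint of that bin, and set
$$\hat\pi\in\arg\min_\pi\ \sum_{j=1}^L\Big|Y_j-\int_{\Delta_j}\pi((t,1])\,dt\Big|.\tag{3}$$
The minimum is over measures on $[0,1]$ with mass $d$ and first moment at most $1$. The statistics in (3) are integrals of piecewise linear functions. Hence $\pi$ may be supported on the endpoints, and (3) is a linear program.

**Theorem 2.** *Suppose $d^{-1/8}\le\varepsilon_n\le1$. With $2n$ copies of each state and probability at least $0.9$,*
$$\sup_{\varphi\ 1\text{-Lipschitz}}\Big|\int\varphi\,d\hat\pi-\int\varphi\,d\pi_Q\Big|\lesssim\varepsilon_n .$$

### 3.3 Optimality and low-rank states

**Theorem 3.** *There is a constant $c>0$ with the following property. If $\varepsilon_n\le1$, no measurement on $n$ copies of $\rho$ estimates $T(\rho,I/d)$ within $c\varepsilon_n$, with probability at least $2/3$, for every $\rho$. The same holds for $F(\rho,I/d)$.*

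The proof draws a quarter of the eigenvalues independently from one of two mixing distributions with matching moments. Changing one eigenvalue at a time reduces the comparison to a rank-one perturbation.

**Corollary 1.** *Equation (1) holds. For states of rank at most $r\ge d_0$, in any dimension at least $r$, it holds with $r$ in place of $d$.*

The proofs are in Appendix C.

## 4 Discussion

The results concern copy complexity under arbitrary joint measurements. We give no efficient circuit for the observables, and we have not optimized constants or run experiments.

Theorems 1 and 3 cover arbitrarily small errors. Theorem 2 requires $\varepsilon_n\ge d^{-1/8}$ because it measures noncommuting observables on the same copies. We leave open whether that restriction can be removed.

## A Preliminaries

We use two published facts.

- **Inertia formula** [Hay68]. If a Hermitian matrix has an invertible diagonal block, its $n_+$ is the sum of $n_+$ of that block and $n_+$ of its Schur complement.
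- **Quantum union bound** [Gao15]. If projections $\Pi_1,\dots,\Pi_L$ are tested in order on a state $\varrho$, all tests succeed with probability at least $1-4\sum_j\operatorname{tr}\varrho(I-\Pi_j)$.

### A.1 Gaussian trace moments

**Lemma 1.** *Let $Y$ be a fixed matrix, $a=\|Y\|_2^2$ and $b=\|Y\|_{\rm op}^2$. Let $Z$ have the transposed shape and independent entries, each either standard complex Gaussian or identically zero. Then*
$$\mathbb E|\operatorname{tr}(YZ)^k|^2\le k(a+kb)^k .$$

*Proof.* For a holomorphic polynomial, setting some Gaussian entries to zero is the same as integrating them out. By Jensen's inequality, we may assume that no entry is zero. By unitary invariance, we may then take $Y$ diagonal with nonnegative entries.

Let $\gamma=(1\,2\cdots k)$. Wick's formula gives
$$\mathbb E|\operatorname{tr}(YZ)^k|^2=\sum_{\pi\in S_k}\ \prod_{\text{cycles }c\text{ of }\gamma\pi\gamma^{-1}\pi^{-1}}\operatorname{tr}(YY^*)^{|c|}.$$
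The centralizer of $\gamma$ has order $k$, so each permutation $\tau$ occurs as the commutator at most $k$ times. Also $\operatorname{tr}(YY^*)^j\le ab^{j-1}$. The sum is therefore at most
$$k\sum_{\tau\in S_k}a^{\mathrm{cyc}(\tau)}b^{k-\mathrm{cyc}(\tau)}=k\prod_{i=0}^{k-1}(a+ib).\qquad\square$$

### A.2 Moment-matched mixing distributions

**Lemma 2.** *For every integer $M\ge2$ there are symmetric random variables $\zeta_0,\zeta_1\in[-1,1]$ whose first $4M$ moments agree, such that*
$$\mathbb E\zeta_0^2\lesssim M^{-2},\qquad \mathbb E|\zeta_1|-\mathbb E|\zeta_0|\gtrsim M^{-1}.$$

*Proof.* Let $D(\theta)=\sum_{|j|<M}(1-|j|/M)e^{ij\theta}$ be the Fejér kernel. Let $W$ be $D^2$ divided by its mean, which is of order $M$. Then $W$ has degree below $2M$ and nonnegative Fourier coefficients, with $\widehat W(j)\gtrsim1$ for $|j|\le M/2$.

Put $p=8M$. For $b\in\{0,1\}$, let $\Theta_b$ take each value $\theta=(2j+b)\pi/p$, $0\le j<p$, with probability $W(\theta)/p$. Set $\zeta_b=\sin\Theta_b$, which is symmetric. For $h$ with summable Fourier coefficients,
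$$\frac1p\sum_{j=0}^{p-1}h\Big(\frac{(2j+b)\pi}p\Big)=\sum_{l\in\mathbb Z}(-1)^{lb}\,\widehat h(lp).$$
For $0\le k\le4M$, the function $W\sin^k$ has degree below $p$. Hence the probabilities sum to one, and $\mathbb E\zeta_b^k$ is the mean of $W\sin^k$ for both $b$. The second moment bound follows from $D^2\sin^2\theta\le4D/M$.

Finally take $h=W|\sin|$. The $k$th Fourier coefficient of $|\sin|$ is $-2/(\pi(k^2-1))$ for even $k$ and zero for odd $k$. Thus $\widehat h(lp)\le0$ for $l\ne0$. Keeping the even $j$ with $|j|\le M/2$ in the convolution gives $-\widehat h(p)\gtrsim M\cdot M^{-2}$. Since $\mathbb E|\zeta_1|-\mathbb E|\zeta_0|=-2\sum_{l\text{ odd}}\widehat h(lp)$, the claim follows. $\square$

## B Proofs in Section 2

### B.1 Proof of Proposition 1

Purify each copy of the two states to the vector with entries $(A_s)_{il}$, $s=1,2$. The operator $\widehat\Phi$ preserves both numbers of copies and commutes with permutations of copies of the same state. Its moments may therefore be computed in bosonic Fock space, in the coherent state with amplitudes $\sqrt n(A_s)_{il}$. Indeed, projecting that state onto fixed particle numbers gives the required tensor powers, with independent Poisson weights.

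Let $a_{s,il}$ be the annihilation operators. A sum over distinct particles is the normally ordered product of the corresponding one-particle operators. So $\widehat\Phi$ is obtained from $\Phi$ by substituting
$$n^{-1}\sum_l a^\dagger_{s,jl}\,a_{s,il}$$
for the $(i,j)$ entry of state $s$, and placing all creation operators on the left.

On the coherent state, $a_{s,il}$ acts as the scalar $\sqrt n(A_s)_{il}$. Displacing the state to the vacuum $\Omega$ replaces $a^\dagger_{s,jl}$ by $a^\dagger_{s,jl}+\sqrt n\,\overline{(A_s)_{jl}}$. The vector obtained by applying $\widehat\Phi$ thus becomes $f(a^\dagger)\Omega$, where
$$f(Z)=\Phi\big(A_1(A_1^*+Z_1/\sqrt n),\,A_2(A_2^*+Z_2/\sqrt n)\big).$$
The mean is $f(0)$. Monomials are orthogonal, with the same squared norms, both when applied to $\Omega$ and under the complex Gaussian measure. Hence the variance is $\|(f(a^\dagger)-f(0))\Omega\|^2=\mathbb E|f(Z)-f(0)|^2$. $\square$

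### B.2 Proof of Proposition 2

Let $S=B^*B$. Then $\operatorname{tr}S=2$ and $-S\preceq Q\preceq S$. Fix $j$ and write $\lambda=\lambda_j$.

For $|u|<\lambda$, the block $uI-\lambda J$ is invertible and has $d$ positive eigenvalues. With $\eta=u/\lambda$, the inertia formula gives
$$n_+(H_t+uI)=d+n_+\!\left(\frac{Q+\eta S}{1-\eta^2}+(\eta\lambda^2-t)I\right).\tag{4}$$
Taking $u=0$ proves the first claim.

For the second, it suffices to count eigenvalues in $(-u,u]$ and then replace $u$ by $2u$. Suppose first that $0<\eta\le1/8$. Let $\alpha_i^\pm$ be the ordered eigenvalues of $(Q\pm\eta S)/(1-\eta^2)$. Then
$$\alpha_i^+\ge\alpha_i^-,\qquad \sum_i(\alpha_i^+-\alpha_i^-)=\frac{4\eta}{1-\eta^2},\qquad \sum_i\max\{\alpha_i^+,0\}\le3 .$$
By (4), the integral of the count over $I_j$ equals
$$\sum_i\big|I_j\cap[\alpha_i^--\eta\lambda^2,\ \alpha_i^++\eta\lambda^2)\big|\le\frac{4\eta}{1-\eta^2}+2\eta\lambda^2m_j,$$
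where $m_j$ is the number of nonempty intersections. We have $m_0\le2d=2/\lambda^2$. For $j\ge1$, a nonempty intersection forces $\alpha_i^+>\lambda^2/8$, so $m_j\le24/\lambda^2$. In both cases the integral is $O(u/\lambda)$.

If $u>\lambda/8$, the integral is at most $4d|I_j|\le4d\lambda^2\lesssim du^3/\lambda$. Summing over $j$ and using $\sum_j\lambda_j^{-1}\le2\sqrt d$ finishes the proof. $\square$

### B.3 Proof of Proposition 3

Let $\kappa(x)$ be the probability density proportional to $(\sin(x/6)/(x/6))^6$, and put $g(x)=\int_{-\infty}^{x/\delta}\kappa$. Then $g$ is entire of exponential type, and
$$|g'(x+iy)|\lesssim\delta^{-1}e^{|y|/\delta}(1+|x|/\delta)^{-6}.\tag{5}$$
The assumption $\varepsilon_n\le1$ gives
$$d\delta^2\le1,\qquad nq^2=\min\{\sqrt n,d\}\ge d/K^2.\tag{6}$$

Let $V$ be the change in $H_t$ when each $A_s^*$ is replaced by $A_s^*+Z_s/\sqrt n$ and each $A_s$ is left fixed. The only nonzero block of $V$ is off-diagonal. It has the form $Z/\sqrt n$, with $Z$ as in Lemma 1. We first analyze $\operatorname{tr}g(H_t+V)$ and then construct the observable.

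**Bounding the bias.** If $\xi$ has density $\kappa$, then $|g(x)-\mathbf 1\{x>0\}|\le\mathbb P(\delta|\xi|\ge|x|)$. Since $\mathbb E|\xi|^3<\infty$, Proposition 2 and (6) give
$$\int_0^1|\operatorname{tr}g(H_t)-d-N(t)|\,dt\le\mathbb E\int_0^1c_t(\delta|\xi|)\,dt\lesssim\delta\sqrt d=\varepsilon_n.\tag{7}$$

**Expanding the fluctuation.** Write $\operatorname{tr}g(H_t+V)-\operatorname{tr}g(H_t)=\sum_{k\ge1}G_k(t)$, with $G_k$ homogeneous of degree $k$ in $V$. Let $R=(z-H_t)^{-1}$. For small $V$, expand $\log\det(z-H_t-V)$ in Cauchy's formula and integrate by parts. This gives
$$G_k(t)=\frac1{2\pi ik}\oint g'(z)\operatorname{tr}(RV)^k\,dz,\tag{8}$$
which holds for all $V$ by homogeneity. By (5), the contour may be taken to be the two lines $|\operatorname{Im}z|=y$, for any $y>0$. We may choose a different $y$ for each $k$.

**Bounding the linear term.** We have $G_1=\operatorname{tr}(g'(H_t)V)$ and $g'(H_t)\succeq0$. Hence $\|G_1(t)\|_{L^2}\le n^{-1/2}\operatorname{tr}g'(H_t)$. By (5),
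$$\operatorname{tr}g'(H_t)\lesssim\delta^{-1}\int_0^\infty c_t(\delta v)(1+v)^{-7}\,dv .$$
Proposition 2 and (6) now yield
$$\int_0^1\|G_1(t)\|_{L^2}\,dt\lesssim\sqrt{d/n}\le Kq.\tag{9}$$

**Two resolvent estimates.** Let $Y$ be the off-diagonal block of $R$ opposite to the nonzero block of $V$. Then $\operatorname{tr}(RV)^k=n^{-k/2}\operatorname{tr}(YZ)^k$. Put $a=\|Y\|_2^2$ and $b=\|Y\|_{\rm op}^2$. For $|\operatorname{Im}z|=y$, we claim that
$$b\le y^{-2},\qquad a\le\min\{2dy^{-2},\,2y^{-4}\},\qquad \int_0^1a\,dt\le\frac{8\pi d}{y}.\tag{10}$$

The bounds involving $y^{-2}$ follow from $\|R\|_{\rm op}\le1/y$. For the bound $2y^{-4}$, let $H_t^0$ be the block-diagonal part of $H_t$, with resolvent $R_0$. The identity $R=R_0+R_0(H_t-H_t^0)R$ writes $Y$ as a product of a block of $R_0$, one of $B$ or $B^*$, and a block of $R$. Now use $\|B\|_2^2=2$.

For the integral, let $P$ project onto the first block. Since $R$ is normal,
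$$a\le\operatorname{tr}(PR^*R)=|\operatorname{Im}\operatorname{tr}(PR)|/y .$$
On $I_j$ we have $\operatorname{tr}(PR)=\lambda_j\,\partial_t\log\det(z-H_t)$. The determinant is a polynomial in $t$ of degree at most $2d$ with no real zero, so its argument has total variation at most $2\pi d$. Since $\sum_j\lambda_j\le4$, this proves (10).

**Bounding the higher terms.** For $k\ge2$, take $y=y_k=4\max\{q,\sqrt{k/n}\}$. By (10), for either value of $q$, we have $a/n\le1/8$ and $kb/n\le1/16$. Using Lemma 1 and $b\le a$,
$$\|\operatorname{tr}(RV)^k\|_{L^2}\le\sqrt k\Big(\frac{a+kb}n\Big)^{k/2}\le\sqrt k\,2^{2-k}\,\frac{(k+1)a}n .$$
Insert this into (8), integrate over $t$, and apply (5) and (10):
$$\int_0^1\|G_k(t)\|_{L^2}\,dt\lesssim\sqrt k\,2^{-k}e^{y_k/\delta}\,\frac d{nq}.$$
By (6), $d/(nq)\le K^2q$. Also, for large $d$,
$$y_k/\delta\le4K+4K^2\sqrt{k/d}\le4K+k/4 .$$
The resulting series in $k$ converges, and $e^{4K}=d^{1/5}$. Together with (9), this gives
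$$\int_0^1\|\operatorname{tr}g(H_t+V)-\operatorname{tr}g(H_t)\|_{L^2}\,dt\lesssim d^{1/5}K^2q\lesssim d^{-1/5}\varepsilon_n,\tag{11}$$
where the last step uses $q=K\varepsilon_n/\sqrt d$.

**Constructing the observable.** The norms $\|H_t\|_{\rm op}$ are uniformly bounded, and $\|V\|_{\rm op}$ has Gaussian tails. Since $g$ has exponential type, it has a Taylor polynomial $g_0$ such that
$$|\operatorname{tr}(g-g_0)(H_t)|\le q,\qquad \|\operatorname{tr}(g-g_0)(H_t+V)\|_{L^2}\le q$$
for all $t,\rho,\sigma$. Set $\Phi_t=\operatorname{tr}g_0(H_t)-d$.

Expanding the block products shows that $\Phi_t$ is a trace polynomial in $A_1A_1^*$ and $A_2A_2^*$. In case (T), the factors are $B^*J^mB=A_1A_1^*+(-1)^mA_2A_2^*$. In case (F), they are $J$ and $BB^*=\operatorname{diag}(A_1A_1^*,A_2A_2^*)$. This expansion remains valid when $A_s$ and $A_s^*$ are treated as independent variables.

Reversing the block products shows that each word has the same real coefficient as its reversal. Hence $\widehat N_t=\widehat\Phi_t$ is Hermitian. By Proposition 1, its mean is $\Phi_t$ and its standard deviation is $\|\operatorname{tr}g_0(H_t+V)-\operatorname{tr}g_0(H_t)\|_{L^2}$. Both claims now follow from (7) and (11), since $q\lesssim d^{-1/5}\varepsilon_n$. $\square$

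## C Proofs in Section 3

Both Poisson numbers are at most $2n$ except with probability $2/n$. So $2n$ copies of each state suffice to simulate the Poisson experiment, at this cost in failure probability.

### C.1 Proof of Theorem 1

The standard deviation is a seminorm on observables. By Proposition 3 and (2), the observable $\int_0^1\widehat N_t\,dt$ has bias $O(\varepsilon_n)$ and standard deviation $O(d^{-1/5}\varepsilon_n)$. Chebyshev's inequality finishes the proof. $\square$

### C.2 Proof of Theorem 2

We have $L\lesssim d^{1/8}\log d$. Put $h=\varepsilon_n/L$, and let $\Pi_j$ be the spectral projection of $O_j$ onto the bin containing $\mathbb EO_j$.

A uniformly shifted grid of width $h$ separates two numbers $x,x'$ with probability at most $|x-x'|/h$. So the expectation of $I-\Pi_j$, averaged over the shift, is at most $\operatorname{sd}(O_j)/h$. By the quantum union bound, every measurement returns the bin of its mean, except with probability
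$$\frac4h\sum_j\operatorname{sd}(O_j)\lesssim Ld^{-1/5}=o(1).$$
On this event, Proposition 3 gives $\sum_j|Y_j-\int_{\Delta_j}N|\lesssim\varepsilon_n$.

Let $\widetilde N(t)=\hat\pi((t,1])$. Since $\pi_Q$ is feasible in (3), we get $\sum_j|\int_{\Delta_j}(\widetilde N-N)|\lesssim\varepsilon_n$. The oscillation of $\widetilde N-N$ on $\Delta_j$ is at most $(\hat\pi+\pi_Q)(\Delta_j)$. Therefore
$$\int_0^1|\widetilde N-N|\le\sum_j\Big|\int_{\Delta_j}(\widetilde N-N)\Big|+\sum_j|\Delta_j|\,(\hat\pi+\pi_Q)(\Delta_j).$$
In the last sum, the first interval contributes at most $2\varepsilon_n$. The others contribute at most $\varepsilon_n\int x\,d(\hat\pi+\pi_Q)\le2\varepsilon_n$. The two measures have equal mass, so integration by parts proves the theorem. $\square$

### C.3 Proof of Theorem 3

Put $M=\lceil\log d\rceil$, $m=\lfloor d/4\rfloor$ and $\tau=1/d$. The assumption gives $\sqrt d\,q\le M$. Let $\gamma>0$ be a small constant.

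**The priors.** Under hypothesis $b\in\{0,1\}$, let $u=\gamma q\zeta_b$, with $\zeta_b$ from Lemma 2. Define
$$\text{(T)}\quad x=(\sqrt\tau+u)^2,\ \ \ell=\tau;\qquad\qquad \text{(F)}\quad x=u^2,\ \ \ell=\gamma^2\min\{q^2,\tau\}.$$
The first $2M$ moments of $x$ agree under the two hypotheses. Its common mean $\bar x$ is at most $2\tau$, because $\mathbb Eu^2\lesssim\gamma^2q^2/M^2\le\gamma^2\tau$.

We have $|x-\ell|\le\Lambda$, where $\Lambda=2\gamma\sqrt\tau q+\gamma^2q^2$ in case (T) and $\Lambda=\gamma^2q^2$ in case (F). Using $nq^2\le d$ and $nq^4\le1$, in both cases
$$\Lambda\le3M^2\ell,\qquad \frac{n\Lambda^2}{m\ell}\lesssim\gamma^2.\tag{12}$$

Draw independent copies $x_1,\dots,x_m$ of $x$, and Haar-random orthonormal vectors $v_1,\dots,v_m\in\mathbb C^{2m}$. Set
$$\beta=\ell-\frac1m\sum_i(x_i-\bar x),\qquad w=m(\bar x+\ell)\le\frac34 .$$
If $|\beta-\ell|\le\ell/2$, define the state
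$$\rho=\Big[\sum_ix_iv_iv_i^*+\beta\Big(I_{2m}-\sum_iv_iv_i^*\Big)\Big]\oplus\frac{1-w}{d-2m}\,I_{d-2m}.$$
Otherwise put $\rho=I/d$. By Hoeffding's inequality and (12), this exception has probability at most $2e^{-\Omega(m/M^4)}$.

**Indistinguishability.** Change the law of one $x_i$ at a time, and condition on all $(x_l,v_l)$ with $l\ne i$. Except with probability $2e^{-\Omega(m/M^4)}$, we have $|\sum_{l\ne i}(x_l-\bar x)|\le m\ell/4$. In that case $|\beta-\ell|\le\ell/2$ for every possible $x_i$.

Let $P$ project onto the orthogonal complement of the other $v_l$ in $\mathbb C^{2m}$. Its rank is $D=m+1$, and $v=v_i$ is uniform on the unit sphere of its range. We can write
$$\rho=\rho_0+\xi\,(vv^*-P/D),\qquad \xi=x_i-\beta .$$
Here $\rho_0$ is a fixed state, equal to $w'P/D$ on this block, where $w'=w-\sum_{l\ne i}x_l\ge m\ell/2$. The variable $\xi$ is affine in $x_i$, and $|\xi|\le3\Lambda$.

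Take inverses on the support of $\rho_0$. For two such states $\rho,\rho'$,
$$\operatorname{tr}(\rho_0^{-1}\rho\rho')=1+\frac{\xi\xi'X}{w'},\qquad X=D|\langle v,v'\rangle|^2-1 .$$
For independent $v,v'$, we have $\mathbb E(D|\langle v,v'\rangle|^2)^k\le k!$, and hence $\mathbb E|X|^k\le2\,k!$.

Let $E$ be the difference between the averages of $\rho^{\otimes n}$ under the two laws of $x_i$. Let $e_k$ be the corresponding difference of the $k$th moments of $\xi$. Then $e_k=0$ for $k\le2M$, and $|e_k|\le2(3\Lambda)^k$. By Cauchy–Schwarz,
$$\|E\|_1^2\le\operatorname{tr}\big[(\rho_0^{-1})^{\otimes n}E^2\big]=\sum_{k>2M}\binom nk\frac{e_k^2\,\mathbb EX^k}{(w')^k}\le8\sum_{k>2M}\Big(\frac{18n\Lambda^2}{m\ell}\Big)^k .$$
By (12), this is $O(d^{-4})$ for small $\gamma$. Summing over the $m$ changes, the two averaged $n$-copy states are at trace distance $o(1)$.

**Separation.** Below, $C_0$ denotes a deterministic quantity that is the same under both hypotheses.

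In case (T), outside the exceptional event,
$$2T(\rho,I/d)=\sum_i|x_i-\tau|+m|\beta-\tau|+C_0=m\,\mathbb E|x-\tau|+C_0+O_P(qM),$$
because $\sqrt m\,\Lambda\lesssim qM$. By the symmetry of $u$,
$$\mathbb E|x-\tau|=\mathbb E\max\{2\sqrt\tau|u|,u^2\},$$
which lies between $2\sqrt\tau\,\mathbb E|u|$ and $2\sqrt\tau\,\mathbb E|u|+\mathbb Eu^2$. By Lemma 2, its values under the two hypotheses differ by at least
$$c_1\gamma\sqrt\tau\,\frac qM-C_1\gamma^2\frac{q^2}{M^2}.$$
Since $q/M\le\sqrt\tau$, this is at least $c_1\gamma\sqrt\tau q/(2M)$ for small $\gamma$.

In case (F), let $u_i$ be the draw that defines $x_i$. Then
$$F(\rho,I/d)=\sqrt\tau\Big(\sum_i|u_i|+m\sqrt\beta\Big)+C_0=m\sqrt\tau\,\big(\mathbb E|u|+\sqrt\ell\big)+C_0+O_P(qM).$$
Here we used $|\sqrt\beta-\sqrt\ell|\le|\beta-\ell|/\sqrt\ell$ and $\Lambda/\sqrt\ell\lesssim qM$. By Lemma 2, the values of $\mathbb E|u|$ differ by $\Omega(\gamma q/M)$.

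In both cases, the target concentrates around two values separated by $\Omega(\sqrt d\,q/M)=\Omega(\varepsilon_n)$. Its fluctuations are $O_P(qM)=o_P(\varepsilon_n)$. An estimator as in the theorem, with $c$ small, would identify the hypothesis with probability at least $2/3-o(1)$. This contradicts indistinguishability. $\square$

### C.4 Proof of Corollary 1

For $0<s\le1$, the inequality $\varepsilon_n\le s$ holds exactly when
$$n\ge\frac{d^2}{\max\{(sK)^2,(sK)^4\}} .$$
Theorem 1, with $s$ a small multiple of $\varepsilon$, gives the upper bound in (1). For the lower bound, take $n$ with $\varepsilon/c\le\varepsilon_n\le2\varepsilon/c$. This is possible, and $\varepsilon_n\le1$, when $\varepsilon\le\varepsilon_0=c/2$. Theorem 3 shows that $n$ copies do not suffice.

For states of rank at most $r$, build the observable with $d=2r$. It is a combination of permutations of copies, so it is defined in every ambient dimension. The two states are supported on a common subspace of dimension at most $2r$. The outcome therefore has the same law as in the $2r$-dimensional problem, and Theorem 1 applies. The lower bound follows by embedding $\mathbb C^r$. $\square$
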